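\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\ch}{\mathit{ch}}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\U}{\mathcal U}
\newcommand{\M}{\mathcal M}
\newcommand{\case}[1]{\medskip\noindent\textbf{#1}}

\title{The total coloring conjecture holds for\\ $K_5$-minor-free graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The total chromatic number $\chi''(G)$ is the least number of colors needed to color the vertices and edges of a graph $G$ so that adjacent or incident elements get different colors. We prove that $\chi''(G)\le\Delta(G)+2$ for every $K_5$-minor-free graph $G$. In particular, the total coloring conjecture holds for all planar graphs, for which the case $\Delta(G)=6$ was open. We also prove that $\chi''(G)=\Delta(G)+1$ if $G$ is $K_5$-minor-free and $\Delta(G)\ge 9$. Yang and Wu had obtained these two conclusions for $\Delta(G)\ge7$ and $\Delta(G)\ge10$, respectively.
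\end{abstract}

\section{Introduction}

Graphs are finite and simple, and undefined terms are as in \cite{Di}. We write $d_G(v)$ or $d(v)$ for the degree of a vertex $v$, $N(v)$ for its set of neighbors, and $\Delta$ and $\delta$ for the maximum and minimum degree. The terms $k$-vertex, $k^+$-vertex and $k^-$-vertex refer to degree exactly, at least and at most $k$, and similarly for neighbors and faces. For $X\subseteq V(G)$, the number of edges with exactly one end in $X$ is denoted by $\partial(X)$.

A \emph{total $k$-coloring} of $G$ assigns one of $k$ colors to each vertex and each edge, with distinct colors on adjacent or incident elements. The least such $k$ is the \emph{total chromatic number} $\chi''(G)$. Clearly $\chi''(G)\ge\Delta+1$. The total coloring conjecture (TCC) of Behzad \cite{Be} and Vizing \cite{Vi} says that one more color always suffices.

\medskip\noindent\textbf{Conjecture A.} Every graph $G$ satisfies $\chi''(G)\le\Delta(G)+2$.

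\medskip\noindent It is known for $\Delta\le5$ \cite{Ro,Ko1,Ko2}. For planar graphs it was proved for $\Delta\ge9$ by Borodin \cite{Bo2}, for $\Delta=8$ (see \cite{Yap}), and for $\Delta=7$ by Sanders and Zhao \cite{SZ} in 1999. The remaining case $\Delta=6$ has been settled only under extra hypotheses. Most recently, Zhu \cite{Zhu} proved it for maximal planar graphs. The equality $\chi''=\Delta+1$ holds for planar graphs with $\Delta\ge9$, by a theorem of Kowalik, Sereni and \v Skrekovski \cite{KSS} that improved \cite{Bo2,BKW,Wang}.

A \emph{minor} of $G$ is a graph obtained from a subgraph of $G$ by contracting edges. Graphs without a $K_5$ minor are called \emph{$K_5$-minor-free}, and they include all planar graphs. Yang and Wu \cite{YW} proved that such graphs satisfy $\chi''\le\Delta+2$ if $\Delta\ge7$, and $\chi''=\Delta+1$ if $\Delta\ge10$. We improve both statements.

\begin{theorem}\label{main}
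Let $G$ be a $K_5$-minor-free graph.
\begin{itemize}
\item[$(1)$] $\chi''(G)\le\Delta(G)+2$, whatever the value of $\Delta(G)$.
\item[$(2)$] If $\Delta(G)\ge9$, then $\chi''(G)=\Delta(G)+1$.
\end{itemize}
\end{theorem}

\begin{corollary}
The total coloring conjecture holds for all planar graphs.
\end{corollary}

The new case $\Delta=6$ of part (1) comes from a statement that does not mention minors.

\begin{theorem}\label{eight}
If a $4$-colorable graph $G$ has a matching $M$ with $\Delta(G-M)\le5$, then $\chi''(G)\le8$.
\end{theorem}

It is known that a $4$-colorable graph with a $\Delta$-edge-coloring satisfies the TCC, because two of the edge color classes can be recolored with the four vertex colors (see \cite{Yap} and \cite{CW}). Zhu \cite{Zhu} extended this idea by removing three matchings from a suitable triangulation so that a subcubic graph remains. We also remove matchings one at a time, but we let each matching miss an independent set of vertices, which then take the color of that matching. These sets are chosen with the matroid version, due to Aharoni and Berger \cite{AB}, of Haxell's theorem on independent transversals \cite{Ha}.

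Part (2) is proved by discharging. From Yang and Wu \cite{YW} we take the plan of working in one planar part of Wagner's decomposition, the suppression of $2$-vertices, and several reductions for $3$-vertices with equal neighborhoods. Other reductions are of the kind used in \cite{BKW,Wang,KSS}. We prove all that we use. Section \ref{structure} contains the structural results, and Section \ref{coloring} the coloring arguments.

\section{Structural properties of $K_5$-minor-free graphs}\label{structure}

Lemmas \ref{matroid}--\ref{decomp} are used for Theorem \ref{main}(1), and Lemmas \ref{wagner} and \ref{unavoid} for Theorem \ref{main}(2). The first lemma is a form of the result of Aharoni and Berger \cite{AB}. We include a proof along the lines of Haxell's argument.

\begin{lemma}\label{matroid}
Let $\M$ be a matroid on $C$ with rank function $r$, and let $J$ be a graph on $C$ with $\Delta(J)\le D$, where $D\ge1$. If $|S|\ge2D\,(r(C)-r(C\setminus S))$ for all $S\subseteq C$, then some base of $\M$ is independent in $J$.
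\end{lemma}

\begin{proof}
Suppose not. Consider tuples $(I;x_1,\dots,x_m)$ with $m\ge0$, where $I$ is a largest set independent in both $\M$ and $J$, and $x_1,\dots,x_m\in C$. Let $Y_i$ be the set of $J$-neighbors of $x_i$ in $I$, and put $Y_{<i}=Y_1\cup\dots\cup Y_{i-1}$. Call the tuple a \emph{chain} if, for every $i$,
\begin{itemize}
\item $x_i$ is not spanned by $I\setminus Y_{<i}$,
\item $x_i$ has no $J$-neighbor in $\{x_1,\dots,x_{i-1}\}\cup Y_{<i}$, and
\item $Y_i\ne\emptyset$ if $i<m$.
\end{itemize}
In a chain the sets $Y_i$ are disjoint and no $x_i$ lies in $I$. Choose a chain for which $(|Y_1|,\dots,|Y_m|,\infty)$ is lexicographically least.

Suppose that $m=0$ or $Y_m\neq\emptyset$. Put $Y=Y_1\cup\dots\cup Y_m$, and let $S$ be the set of elements not spanned by $I\setminus Y$. Since $I$ is not a base, $|S|\ge2D(|Y|+1)$. The set $\{x_1,\dots,x_m\}\cup Y$ has at most $2D|Y|$ neighbors in $J$. So some element of $S$ extends the chain, contrary to our choice.

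Hence $Y_m=\emptyset$. By the maximality of $I$, the set $I+x_m$ contains a circuit $Q$, and $Q$ meets $Y_{<m}$ by the first condition. Take the least $j$ with $Q\cap Y_j\neq\emptyset$, pick $y\in Q\cap Y_j$, and put $I'=I-y+x_m$. Then $I'$ is independent in $\M$ and in $J$. For $i\le j$, the sets $I'\setminus Y_{<i}$ and $I\setminus Y_{<i}$ have the same span. So $(I';x_1,\dots,x_j)$ is a chain, with sets $Y_1,\dots,Y_{j-1},Y_j-y$. This again contradicts our choice.
\end{proof}

By the Gallai--Edmonds theorem (see \cite{LP}), every graph $K$ has a vertex set $A$ and a family $\X$ of vertex sets of components of $K-A$ with the following properties:
\begin{itemize}
\item $K[X]-x$ has a perfect matching whenever $x\in X\in\X$, so that $|X|$ is odd;
\item the other components of $K-A$ have perfect matchings;
\item the vertices of $A$ can be matched into distinct members of $\X$.
\end{itemize}
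We call $(A,\X)$ the \emph{decomposition} of $K$. A vertex of $X\in\X$ is \emph{inner} if it has no neighbor in $A$. Put
\[
\omega(X)=\sum_{xa\in E(K),\ x\in X,\ a\in A}\frac1{d_K(a)}\ \ge\ \frac{\partial(X)}{\Delta(K)}.
\]

\begin{lemma}\label{select}
Let $(A,\X)$ be the decomposition of $K$. Let $C_X$ $(X\in\X)$ be disjoint finite sets, and let $J$ be a graph on their union with $\Delta(J)\le D$, where $D\geq 1$. Suppose that
\[
|C_X|+2D\,\omega(X)\ge 2D\qquad\text{for all }X\in\X. \tag{I}
\]
Then there are $\U\subseteq\X$ and elements $u_X\in C_X$ $(X\in\U)$, pairwise nonadjacent in $J$, such that $K-\bigcup\U$ has a perfect matching.
\end{lemma}

\begin{proof}
The subfamilies of $\X$ that can be matched into $A$ form a transversal matroid of rank $|A|$. Let $\rho$ be its rank function and $\rho^*$ that of its dual. If $\U$ is a base of the dual, then $K-\bigcup\U$ has a perfect matching. Form a matroid $\M$ on $C=\bigcup C_X$ from the dual by replacing each $X$ with the parallel class $C_X$, and let $r$ be its rank function.

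For $S\subseteq C$, put $\Y=\{X:C_X\subseteq S\}$. Then $r(C\setminus S)=\rho^*(\X)-(|\Y|-\rho(\Y))$. By the defect form of Hall's theorem, $|\Y|-\rho(\Y)=|\Y'|-|A'|$ for some $\Y'\subseteq\Y$, where $A'$ is the set of vertices of $A$ with a neighbor in $\bigcup\Y'$. Since $\sum_{X\in\Y'}\omega(X)\le|A'|$, condition (I) gives
\[
\rho^*(\X)-r(C\setminus S)\le\sum_{X\in\Y'}(1-\omega(X))\le\frac{|S|}{2D}.
\]
Taking $S=\emptyset$ shows that $r(C)=\rho^*(\X)$. So Lemma \ref{matroid} applies, and the base it provides is the required set of elements $u_X$.
\end{proof}

If $u_X\in X$ for all $X\in\U$, then adding perfect matchings of the graphs $K[X]-u_X$ gives a matching of $K$ that misses exactly the vertices $u_X$. These vertices are pairwise nonadjacent in both $K$ and $J$.

\begin{lemma}\label{first}
Every $K_5$-minor-free graph $G$ with $\Delta(G)\le6$ has a matching that covers all $6$-vertices.
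\end{lemma}

\begin{proof}
Let $(A,\X)$ be the decomposition of $G$. A $K_5$-minor-free graph on $n\ge3$ vertices has at most $3n-6$ edges \cite{Di}. So if $X\in\X$ consists of $6$-vertices, then $\partial(X)\ge6$ and $\omega(X)\ge1$, and we put $C_X=\emptyset$. For every other $X$, let $C_X$ consist of two new elements. Apply Lemma \ref{select} with $D=1$ and $J$ edgeless. Each $X\in\U$ contains a $5^-$-vertex, and we extend the matching so that it covers the rest of $X$.
\end{proof}

Let $F$ be a graph and $U\subseteq V(F)$. A set $X=\{h,v_1,v_2,v_3,v_4\}$ with $h\in U$ is \emph{exceptional} for $(F,U)$ if the edges of $F$ meeting $X$ are $hv_1,\dots,hv_4$ together with one of the following.
\begin{description}
\item[(E1)] The cycle $v_1v_2v_3v_4$, where $v_1,v_2,v_3\notin U$, and, exactly when $v_4\in U$, one edge leaving $X$ at $v_4$.
\item[(E2)] The triangle $v_1v_2v_3$, the edge $v_1v_4$ and one edge leaving $X$ at $v_4$, where $v_1\in U$ and $v_2,v_3,v_4\notin U$.
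\end{description}
In the next lemma, matchings and vertex sets are indexed by the colors they will receive.

\begin{lemma}\label{decomp}
Let $M_5$ be a matching of a graph $G$ such that $G-M_5$ is $5$-regular. Then there are edge-disjoint matchings $M_6,M_7,M_8$ of $G-M_5$, disjoint independent sets $U_6,U_7,U_8$ of $G$, and disjoint vertex sets $X_1,\dots,X_p$ $(p\ge0)$ with the following properties, where $F=G-(M_5\cup\dots\cup M_8)$ and $U=U_6\cup U_7\cup U_8$.
\begin{description}
\item[$(1)$] $M_i$ covers no vertex of $U_i$, for $i=6,7,8$.
\item[$(2)$] A vertex outside $X_1\cup\dots\cup X_p$ has degree $3$ in $F$ if it is in $U$, and degree $2$ otherwise.
\item[$(3)$] Each $X_j$ is exceptional for $(F,U)$, and meets neither $U_8$ nor an edge of $M_8$.
\end{description}
\end{lemma}

\begin{proof}
Write $G_i=G-(M_5\cup\dots\cup M_i)$. We apply Lemma \ref{select} three times. In each step, $(A,\X)$, $\partial$, $\omega$ and ``inner'' refer to the graph $K$ of that step. The edges of $J$ are the edges of the matchings already chosen that have both ends in $\bigcup C_X$.

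\case{Step 1: the matching $M_6$.} Take $K=G_5$ and $D=1$. If $\partial(X)\ge5$, put $C_X=\emptyset$. If $\partial(X)\le4$, then $|X|\ge7$, since $\partial(X)\ge|X|(6-|X|)$. In this case let $C_X$ be the set of inner vertices of $X$, so that $|C_X|\ge3$. Thus (I) holds. We obtain a matching $M_6$ that misses exactly a set $U_6$, which is independent in $G$.

Each $x\in U_6$ is inner in its own member $X$ of $\X$. It has five neighbors in $X$, of which at most four are not inner. Choose an inner neighbor $x'$ of $x$, and let $P=\{x':x\in U_6\}$. All $G_5$-neighbors of $x$ and $x'$ lie in $X$. Hence
\[
\text{no vertex has two $G_5$-neighbors in $U_6$, or two in $P$.}\tag{II}
\]

\case{Step 2: the matching $M_7$.} Take $K=G_6-\{xx':x\in U_6\}$ and $D=2$. In $K$, the vertices of $P$ have degree $3$ and all others have degree $4$. Let $C_X$ consist of the vertices of $X\setminus U_6$ that are inner or belong to $P$. For (I) it suffices to show that $|C_X|+\partial(X)\ge4$.

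If $|X|=1$, this is clear. If $|X|=3$, each vertex of $X$ contributes at least $2$ to $|C_X|+\partial(X)$. Let $|X|\ge5$ and $\partial(X)\le3$. We have $|C_X|+\partial(X)\ge|X\setminus U_6|$, which is enough if $|X\cap U_6|\le1$. Two vertices of $X\cap U_6$ would have, by (II), eight distinct neighbors outside $U_6$, at least five of them in $X$. So (I) holds.

We obtain a matching $M_7$ of $K$ that misses exactly a set $U_7$. This set is disjoint from $U_6$. It is independent in $G$, because each deleted edge $xx'$ has an end in $U_6$. Moreover,
\[
\text{no vertex outside $U_6$ has two $G_6$-neighbors in $U_7$.}\tag{III}
\]
Indeed, such a vertex would be adjacent in $K$ to two vertices of $U_7$, and these lie in different members of $\X$. So it would belong to $A$. Then neither of the two vertices is inner, so both are in $P$, contrary to (II).

\case{Step 3: the matching $M_8$.} Take $K=G_7$ and $D=3$. Put $W=U_6\cup U_7$ and $T=V(G)\setminus W$. In $K$, the vertices of $W$ have degree $4$ and those of $T$ have degree $3$. For $X\in\X$, write $\tau=|X\cap T|$ and $\partial=\partial(X)$. We claim that
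\[
\tau+6\omega(X)\ge6,\quad\text{or $X$ is exceptional for $(K,W)$.}
\]
An edge leaving $X$ contributes $\frac32$ to $6\omega(X)$ if its other end is in $W$, and $2$ otherwise. If $X$ is a single vertex of $W$, then $6\omega(X)\ge6$. A vertex of $T$ has at most two neighbors in $W$, by (II) and (III). So if $X$ is a single vertex of $T$, then $\tau+6\omega(X)\ge1+\frac32+\frac32+2=6$.

Let $|X|\ge3$. We are done if $\tau+\partial\ge6$. Summing degrees over $X$ shows that $\tau+\partial$ is even, so assume that $\tau+\partial\le4$. If $|X|=3$, then $\partial\ge3\tau+4(3-\tau)-6=6-\tau$, a contradiction. Hence $|X|\ge5$.

Put $n_i=|X\cap U_i|$ for $i=6,7$. By (II), each vertex of $U_7$ has at least three neighbors in $T$. So (III) gives $3n_7\le\tau+\partial\le4$, that is, $n_7\le1$. Next, (II) gives $4n_6\le\tau+n_7+\partial\le5$, that is, $n_6\le1$. It follows that $|X|=5$ and $(\tau,\partial)$ is $(4,0)$ or $(3,1)$. In both cases $X$ spans eight edges, and some $h\in X\cap W$ has all four of its neighbors in $X$. Then $K[X]-h$ has four vertices and four edges, so it is a $4$-cycle or a triangle with a pendant edge. Comparing degrees gives (E1) or (E2), respectively. This proves the claim.

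If $X$ is exceptional, let $C_X$ consist of six new elements, isolated in $J$. Otherwise put $C_X=X\cap T$. Then (I) holds. Let $X_1,\dots,X_p$ be the exceptional members of the resulting family $\U$, and let $U_8$ consist of the vertices $u_X$ of its other members. Let $M_8$ be a matching of $K$ that misses exactly $U_8\cup X_1\cup\dots\cup X_p$. The set $U_8\subseteq T$ is independent in $G$, and (1)--(3) follow.
\end{proof}

We turn to graphs of larger maximum degree. The \emph{Wagner graph} is the $8$-cycle with its four long diagonals. It is cubic and triangle-free.

\begin{lemma}[Wagner \cite{Wa}, see also \cite{Di}]\label{wagner}
An edge-maximal $K_5$-minor-free graph on at least four vertices has a tree-decomposition in which adjacent parts meet in cliques of size at most $3$, and each part induces a plane triangulation or the Wagner graph.
\end{lemma}

After splitting parts along separating triangles, we may assume that every triangle of such a triangulation bounds a face.

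Call a vertex \emph{small} if its degree is at most $4$. \emph{Twins} are two $3$-vertices with the same neighbors. A \emph{kite} at a vertex $v$ is a pair $(w,Z)$, where $w$ is a $5^-$-neighbor of $v$ and $Z\subseteq N(v)\cap N(w)$. Its edges are $vw$ and $vz,wz$ for $z\in Z$. Its \emph{defect} is $d(w)-1-|Z|$ if $w$ is small, and $5-|Z|$ if $d(w)=5$. Two kites $(u,Z)$ and $(w,Z')$ at $v$ are \emph{disjoint} if $u\ne w$ and $Z\cap Z'=\emptyset$.

\begin{lemma}\label{unavoid}
Let $k\ge10$. No $K_5$-minor-free graph $G$ with $\delta(G)\ge2$ and $\Delta(G)\le k-1$ has all of the following properties, for every vertex $v$.
\begin{description}
\item[(a)] If $u$ is a small neighbor of $v$, then $d(u)+d(v)\ge k+1$.
\item[(b)] No triangle contains two $5$-vertices, or a $5$-vertex and two $6$-vertices.
\item[(c)] If $(u,Z)$ is a kite at $v$ with $u$ small and $d(u)+d(v)=k+1$, then every kite at $v$ disjoint from it has defect at least $d(u)-1+|Z|$.
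\item[(d)] The vertex $v$ has at most one $2$-neighbor. If it has one that lies in a triangle, then no edge from $v$ to a $3$-vertex lies in a triangle.
\item[(e)] Let $(u,Z)$ and $(w,Z')$ be disjoint kites at $v$, where $d(u)=3$, $|Z|=2$, $w$ is small, and $(w,Z')$ has defect at most $1$. Then $u$ and $w$ are the only small neighbors of $v$.
\item[(f)] If a $2$-vertex has neighbors $v$ and $x$, then at most one $3$-vertex is adjacent to $v$, to $x$ and to a neighbor of $v$ other than $x$.
\item[(g)] Let $u,u'$ be twins with neighbors $v,x,y$. Call a neighbor $w\notin\{u,u'\}$ of $v$ \emph{loose} if $d(w)=2$, or if $d(w)=3$ and $vw$ lies in a triangle.
 \begin{description}
 \item[(g1)] If $vx\in E(G)$, then $v$ has no loose neighbor.
 \item[(g2)] If $vx,vy\in E(G)$, then every kite at $v$ disjoint from $(u,\{x,y\})$ and from $(u',\{x,y\})$ has defect at least $3$.
 \item[(g3)] If $w$ is loose, then $u,u',w$ are the only $3^-$-neighbors of $v$.
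 \end{description}
\item[(h)] At most one pair of twins is adjacent to $v$. In particular, no three $3$-vertices have the same neighbors.
\end{description}
\end{lemma}

\begin{proof}
Suppose that $G$ has all these properties. By (a), the neighbors of a $2$-vertex have degree $k-1\ge9$, those of a $3$-vertex are $8^+$-vertices, and those of a $4$-vertex are $7^+$-vertices. Throughout the proof, $d$ denotes the degree in $G$.

\begin{claim}\label{piece}
There is a connected plane graph $H$ with $V(H)\subseteq V(G)$, and a clique $S$ of $H$ with $|S|\le3$, which bounds a face if $|S|=3$, such that the following hold.
\begin{description}
\item[(i)] Every vertex of $H-S$ has degree at least $3$ in $G$, and some vertex of $H-S$ has degree at least $4$ in $G$.
\item[(ii)] The edges of $H$ at a vertex $v\notin S$ are its edges in $G$, up to two possible changes. First, the edge to one of two twins may be deleted. Second, the edge to a $2$-vertex with neighbors $v$ and $x$ may be deleted if $vx\in E(G)$, or replaced by a \emph{virtual} edge $vx$ if $vx\notin E(G)$.
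\end{description}
\end{claim}

\begin{proof}
Extend $G$ to an edge-maximal $K_5$-minor-free graph $G^+$ on the same vertices. Take a tree-decomposition $(V_s)$ as above and root the tree. The \emph{top} of a vertex is the node closest to the root whose part contains it. Among the tops of the $4^+$-vertices of $G$, choose a node $s$ farthest from the root. Let $S$ be the intersection of $V_s$ with its parent part, with $S=\emptyset$ if $s$ is the root. Let $Y$ be the set of vertices whose top is a proper descendant of $s$.

The vertices of $Y$ are $3^-$-vertices, so their neighbors are not in $Y$. Hence the neighbors of each vertex of $Y$ form a clique of $G^+[V_s]$. Also, all neighbors of vertices of $V_s\setminus S$ lie in $V_s\cup Y$. If $G^+[V_s]$ were the Wagner graph, then $Y$ would consist of $2$-vertices. By (d), a $4^+$-vertex of $V_s\setminus S$ would then be a $4$-vertex with a $2$-neighbor, contrary to (a). So $G^+[V_s]$ is a triangulation in which every triangle bounds a face.

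Discard the vertices of $Y$ whose neighbors all lie in $S$, and then one vertex from each remaining pair of twins in $Y$. By (h), the remaining $3$-vertices of $Y$ can be drawn in distinct faces. Draw each remaining $2$-vertex of $Y$ alongside the edge joining its neighbors. Now delete the edges that are not in $G$, except those inside $S$. For each $2$-vertex of $G$ outside $S$, delete it if its neighbors are adjacent, and suppress it otherwise. Let $H$ be the component containing a $4^+$-vertex of $V_s\setminus S$, and reset $S=\emptyset$ if $H$ avoids $S$. Then (i) is clear, and (ii) follows from (d) and (h).
\end{proof}

Call the vertices of $S$ \emph{roots}, and call a non-root $w$ \emph{poor} if $d(w)\le5$. Both ends of a virtual edge have degree $k-1$ in $G$. A non-root $7^-$-vertex has the same edges in $H$ as in $G$. By (a) and (b), no $3$-face of $H$ contains two poor vertices. Let $t(e)$ be the number of $3$-faces incident with an edge $e$.

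Give each vertex $v$ of $H$ the initial charge $d_H(v)-6$, and each face $f$ the initial charge $2d_H(f)-6$. By Euler's formula the charges sum to $-12$. The final charge $\ch$ is obtained by two rules.
\begin{description}
\item[R1.] A $4^+$-face sends $\frac12$ along each edge of its boundary walk that has a poor end. This amount is shared equally between the poor ends of the edge.
\item[R2.] Let $v$ be a root or a vertex with $d(v)\ge7$, and let $w$ be a poor neighbor of $v$. Then $v$ sends to $w$ the amount $\frac12t(vw)$ if $d(w)=3$, the amount $\frac12$ if $d(w)=4$ and $t(vw)=2$, and the amount $\frac13$ if $d(w)=5$ and $t(vw)=2$.
\end{description}
We show that the roots together end with more than $-12$ and that every other element ends with nonnegative charge. This is a contradiction.

\case{Case F: faces.} A $3$-face keeps charge $0$. A face of degree $\ell\ge4$ ends with at least $2\ell-6-\frac\ell2\ge0$.

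\case{Case V0: roots.} A root sends at most $\frac12$ for each incident $3$-face containing a poor vertex. If $|S|\le2$, each root $v$ therefore has $\ch(v)\ge\frac12d_H(v)-6>-6$.

Let $|S|=3$. A root with $d_H(v)=2$ ends with $-4$. A root with $d_H(v)=3$ ends with at least $-4$, with equality only if it has a poor $3$-neighbor adjacent to all three roots. A root with $d_H(v)\ge4$ ends with at least $d_H(v)-6-\frac12(d_H(v)-1)>-4$. So the total exceeds $-12$ unless $H$ is $K_3$ or $K_4$, which Claim \ref{piece} excludes.

\medskip From now on $v$ is not a root, and $h=d_H(v)$.

\case{Case V1: $d(v)\le6$.} A $6$-vertex keeps charge $0$. A $3$-vertex receives $1$ along each edge, and a $4$-vertex receives at least $\frac12$ along each edge.

Let $d(v)=5$. If all faces at $v$ are $3$-faces, then by (b) at least three neighbors of $v$ are roots or $7^+$-vertices, and each sends $\frac13$. Otherwise two edges at $v$ are incident with a $4^+$-face, and each brings $v$ at least $\frac12$. This is true even if the other end of the edge is poor, because the edge then has $4^+$-faces on both sides. So $\ch(v)\ge0$.

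\medskip For the remaining cases, let $\sigma$ be the total amount sent by $v$. We need $\sigma\le h-6$. Call a neighbor \emph{paid} if it receives charge from $v$. There are $h$ angles at $v$. A paid neighbor $w$ with $t(vw)=2$ \emph{occupies} the two angles next to $vw$. A paid $3$-neighbor with $t(vw)=1$ occupies the angle in its $3$-face and half of its other angle. Nothing is occupied twice. The \emph{flanks} of $w$ are the third vertices of the $3$-faces on $vw$. Since $h>4$, two different neighbors cannot have the same two flanks.

\case{Case V2: $d(v)=7$.} Here $h=7$. If only $5$-neighbors are paid, then $\sigma\le3\cdot\frac13$. Otherwise $k=10$ and some $4$-neighbor $u$, with flanks $x,y$, is paid. Any other paid neighbor $w$ has a flank $z\notin\{x,y\}$, and the kite $(w,\{z\})$ has defect at most $4$. This contradicts (c) applied to $(u,\{x,y\})$. So $\sigma=\frac12$.

\case{Case V3: $d(v)=8$.} Suppose that no $3$-neighbor is paid. If $h=8$, then $\sigma\le4\cdot\frac12$. If $h=7$, then the two angles next to the remaining twin are not in $3$-faces, so $\sigma\le2\cdot\frac12$.

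Suppose that a $3$-neighbor $u$ is paid. Then $k=10$, and by (c) $u$ is the only $3$-neighbor of $v$ in $G$. So $h=8$, and at most three other neighbors are paid. If $t(vu)=1$, then $\sigma\le4\cdot\frac12$. If $t(vu)=2$, then $v$ has no $4$-neighbor by (c), and $\sigma\le1+3\cdot\frac13$.

\case{Case V4: $d(v)\ge9$ and $h=d(v)$.} Let $n$ be the number of neighbors that receive $1$ from $v$. Every other paid neighbor receives at most $\frac12$ and occupies at least $\frac32$ angles. If $n=0$, then $\sigma\le\frac h3\le h-6$. If $n=1$, then $\sigma\le1+\frac12\lfloor\frac23(h-2)\rfloor\le h-6$.

Let $n\ge2$, and let $u,u'$ receive $1$. Suppose that there is a virtual edge $vx$, replacing a $2$-vertex $m$. By (f), one of $u,u'$, say $u$, does not have $x$ as a flank. Then (e), applied to $u$ with its two flanks and to $(m,\emptyset)$, forbids $u'$. So no edge at $v$ is virtual. Some flank $z$ of $u'$ is not a flank of $u$. By (e) applied with $(u',\{z\})$, the vertex $v$ has no small neighbor except $u$ and $u'$. Hence $\sigma\le2+\frac13\cdot\frac{h-4}2\le h-6$.

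\case{Case V5: $d(v)\ge9$, and $v$ has lost a $2$-neighbor but no twin.} Here $h\ge8$. By (d), no edge at $v$ is virtual and no $3$-neighbor is paid. So $\sigma\le\frac h4\le h-6$.

\case{Case V6: $d(v)\ge9$, and $v$ has lost a twin.} Let $u$ be the remaining twin, with neighbors $v,x,y$.

Suppose that $t(vu)=2$. One of $vx,vy$ is an edge of $G$, so $v$ has no $2$-neighbor by (g1). Hence both are edges of $G$, and $h\ge8$. By (g1), no other $3$-neighbor is paid. A paid $4$-neighbor would have a flank outside $\{x,y\}$, contrary to (g2). So $\sigma\le1+\frac13\cdot\frac{h-2}2\le h-6$.

Suppose that $t(vu)=1$, with flank $x$. If $vx\in E(G)$, use (g1). If $vx$ is virtual, use (g3) and (d). In both cases $h=d(v)-1\ge8$ and no other $3$-neighbor is paid. So $\sigma\le\frac12+\frac{h-2}4\le h-6$.

Suppose that $t(vu)=0$. Then at most $h-2$ angles at $v$ lie in $3$-faces. If $v$ has a $2$-neighbor in $G$, then $h\ge7$, and no $3$-neighbor is paid by (g3). So $\sigma\le\frac12\lfloor\frac{h-2}2\rfloor\le h-6$. Otherwise $h\ge8$, and by (g3) at most one $3$-neighbor is paid. Then $\sigma\le\max\{1+\frac{h-4}4,\ \frac12+\frac{h-3}4,\ \frac{h-2}4\}=\frac h4\le h-6$.

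This proves Lemma \ref{unavoid}.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{coloring}

We use the following theorem of Borodin \cite{Bo1} and of Erd\H os, Rubin and Taylor \cite{ERT}. Suppose that each vertex of a connected graph has a list of colors at least as large as its degree. Then the graph can be colored from these lists if some list is larger than the degree of its vertex, or if some block is neither complete nor an odd cycle. We also use the fact that a cycle can be colored from lists of size $2$ unless it is odd and all lists are equal.

\begin{lemma}\label{four}
Let $F$ be a graph with $\Delta(F)\le3$, let $T$ be a set of $2^-$-vertices of $F$, and let $c:T\to\{1,2,3,4\}$ be a proper coloring of $F[T]$. Then $F$ has a proper edge coloring with colors $1,2,3,4$ in which no edge at a vertex $v\in T$ has color $c(v)$.
\end{lemma}

\begin{proof}
Assume that $F$ is connected and has an edge. An edge $uv$ has $4-|\{u,v\}\cap T|$ permitted colors, and this is at least its degree $d(u)+d(v)-2$ in the line graph. So we may assume equality for every edge. Then the vertices in $T$ have degree $2$ and all others have degree $3$.

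If $F$ is not a cycle, it contains a cycle and a further edge meeting that cycle. These edges lie in one block of the line graph, which has at least four vertices and contains a triangle. The block is not an odd cycle, and it is not complete since $\Delta(F)\le3$. So the coloring exists. If $F$ is a cycle and all lists are equal, then $c$ uses only two colors, so the cycle is even. Again the coloring exists.
\end{proof}

\begin{proof}[Proof of Theorem \ref{eight}]
If $G-M$ is not $5$-regular, take two copies of $G$ and $M$, and join the two copies of each vertex that has degree less than $5$ in $G-M$. The new graph is $4$-colorable, as we may shift the colors cyclically in the second copy. Repeating this, we may assume that $G-M$ is $5$-regular.

Apply Lemma \ref{decomp} with $M_5=M$, and let $c$ be a proper vertex coloring of $G$ with colors $1,2,3,4$. Give color $i$ to the edges of $M_i$ for $5\le i\le8$, and to the vertices of $U_i$ for $6\le i\le8$. Give each vertex $v\notin U$ the color $c(v)$. By Lemma \ref{decomp}(1) and the independence of the sets $U_i$, this partial total coloring is proper.

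Delete from $F$ the edges inside the sets $X_j$. Lemma \ref{four}, with $T=V(G)\setminus U$, colors the remaining edges of $F$ with $1,2,3,4$. It remains to color the eight edges of $F$ inside each exceptional set $X_j=\{h,v_1,\dots,v_4\}$. Color $8$ is available for all of them by Lemma \ref{decomp}(3).

In case (E1), exactly one color $f_i\in\{1,2,3,4\}$ is forbidden at each $v_i$, namely its own color or that of its leaving edge. Also $f_2\ne f_3$. Color $v_1v_2$ and $v_3v_4$ with $8$. Of the three $2$-subsets of $\{1,2,3,4\}$ that contain $f_1$, choose one, $Q$, that is neither $\{f_1,f_4\}$ nor the complement of $\{f_2,f_3\}$. Color $hv_2,hv_3$ with the colors of $Q$, and $hv_1,hv_4$ with the other two colors, so that $hv_i$ avoids $f_i$. This is possible because $f_2\ne f_3$ and $f_1\in Q$. By the choice of $Q$, a color in $\{1,2,3,4\}$ remains for each of $v_2v_3$ and $v_1v_4$.

In case (E2), color $hv_1$ and $v_2v_3$ with $8$. Color $v_4h$ and $v_4v_1$ with the two colors in $\{1,2,3,4\}$ not yet used at $v_4$. Each edge of the $4$-cycle $hv_2v_1v_3$ now has at least two available colors, so this cycle can be colored.
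\end{proof}

\begin{proof}[Proof of Theorem \ref{main}$(1)$]
A $K_5$-minor-free graph is $4$-colorable, by Wagner's theorem \cite{Wa} and the Four Color Theorem \cite{RSST}. So the case $\Delta=6$ follows from Lemma \ref{first} and Theorem \ref{eight}. The case $\Delta\le5$ is known for all graphs \cite{Ro,Ko1,Ko2}, and the case $\Delta\ge7$ is \cite[Theorem 1(1)]{YW}. (The last case also follows from Lemma \ref{four} and the theorem of Feng, Gao and Wu \cite{FGW} that $K_5$-minor-free graphs with $\Delta\ge7$ are $\Delta$-edge-colorable.)
\end{proof}

We now prove Theorem \ref{main}(2). Fix $k\ge10$. Let $G$ be a $K_5$-minor-free graph with $\Delta(G)\le k-1$ that has no total $k$-coloring, with $|V(G)|+|E(G)|$ least. We verify properties (a)--(h), which contradicts Lemma \ref{unavoid}.

A small vertex is adjacent or incident to at most eight elements, so it can be colored last. We therefore leave small vertices uncolored. For $\Gamma\subseteq E(G)$, a \emph{coloring of $G-\Gamma$} is a proper partial total $k$-coloring of $G$ in which the edges outside $\Gamma$ and the $5^+$-vertices are colored. If each edge of $\Gamma\neq\emptyset$ has a small end, such a coloring exists by minimality. We denote the current coloring by $\psi$. A color is \emph{missing} at $v$ if it is used neither on $v$ nor on an edge at $v$. A vertex with $j$ uncolored edges misses at least $j$ colors.

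\case{Property (a).} If $u$ is small and $d(u)+d(v)\le k$, then in a coloring of $G-uv$ at most $k-1$ colors are forbidden on $uv$. This proves (a). Since $G$ has no isolated vertex, it follows that $\delta(G)\ge2$. Also, no small vertex has a $6^-$-neighbor.

\case{Property (b).} Let $uu'x$ be a triangle with $d(u)=d(u')=5$. Take a total $k$-coloring of $G-uu'$ and uncolor $u$ and $u'$. Each of $u$, $u'$ and $uu'$ has at most eight forbidden colors. So these three elements can be colored, unless $k=10$ and the same eight colors are forbidden on all three. In that case each of the eight colors occurs exactly once around $u$, once around $u'$, and once on the edges adjacent to $uu'$. The first of these facts shows that $\psi(x)$ is not on an edge at $u$, and the second that it is not on an edge at $u'$. This contradicts the third.

Let $uvw$ be a triangle with $d(u)=5$ and $d(v)=d(w)=6$. Take a total $k$-coloring of $G-uv$ and uncolor $u$. We first color $uv$. If this is not immediately possible, then the colors missing at $v$ are exactly the four edge colors at $u$. Let $\alpha$ be missing at $w$. If $\alpha$ is missing at $u$, recolor $uw$ with $\alpha$. Otherwise recolor $vw$ with $\alpha$. In both cases the old color of the recolored edge can be used on $uv$.

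Since $u$ cannot be colored, $k=10$, and the set $B$ of the five edge colors at $u$ is the complement of the set of colors of its five neighbors. Any recoloring of edges that changes $B$ would free a color for $u$. So the three colors missing at $v$ lie in $B$. Together with $\psi(uv)$ they form a $4$-set $B_v\subseteq B$. Define $B_w$ in the same way. As $|B_v\cap B_w|\ge3$, some color $\alpha$ is missing at both $v$ and $w$. Then $\psi(vw)\in B$, for otherwise we could recolor $vw$ with $\alpha$ and move its old color to $uv$. Thus $B_v=B_w=B\setminus\{\psi(vw)\}$.

Consequently any color of $B$ can be made missing at $v$ without changing $B$, by recoloring $vw$ with $\alpha$ or by swapping the colors of $uv$ and $uw$ if necessary. Since $\psi(w)\notin B$ and $v$ has only four neighbors besides $u$ and $w$, some color of $B$ is on no neighbor of $v$. Make it missing at $v$, recolor $v$ with it, and give the old color of $v$ to $u$. This contradiction proves (b).

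\medskip The remaining properties use one operation. Consider a coloring of $G-\Gamma$, and a color $\alpha$ missing at $v$. To \emph{trade} $\alpha$ for $\beta$ is to recolor edges outside $\Gamma$ so that $\beta$ replaces $\alpha$ in the set of colors missing at $v$, while the missing colors at all other ends of edges of $\Gamma$ stay the same.

\begin{claim}\label{kite}
Let $(w,Z)$ be a kite at $v$ of defect $b$ that has no edge in $\Gamma$, where $w$ is not an end of an edge of $\Gamma$. Then all but at most $b$ of the colors missing at $v$ can be traded by recoloring edges of this kite.
\end{claim}

\begin{proof}
Let $O$ consist of the colors of the edges at $w$ outside the kite, together with $\psi(w)$ if $d(w)=5$. Then $|O|=b$. Let $\alpha_0$ be missing at $v$. As long as $\alpha_{i-1}=\psi(wz_i)$ for some $z_i\in Z$, put $\alpha_i=\psi(vz_i)$. The map $\psi(wz)\mapsto\psi(vz)$ is injective, and $\alpha_0$ is not in its image. So the sequence stops at some $\alpha_j$, and different colors $\alpha_0$ give different last terms.

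Suppose that $\alpha_j\notin O$. If $j=0$, recolor $vw$ with $\alpha_0$. If $j>0$, swap the colors of $vz_i$ and $wz_i$ for $i=1,\dots,j$. In both cases $\alpha_0$ is traded.
\end{proof}

\case{Property (c).} In a coloring of $G-uv$, at least $k-d(v)=d(u)-1$ colors are missing at $v$. So these are exactly the colors of the other edges at $u$. Let $R$ consist of these colors and the colors $\psi(vz)$, $z\in Z$. Then $|R|=d(u)-1+|Z|$. Uncolor the edge set $\Gamma$ of the kite $(u,Z)$, so that all colors of $R$ are missing at $v$.

Suppose that some $\alpha\in R$ is traded for $\beta$. Restore the old colors on $\Gamma-uv$, swapping those of $vz$ and $uz$ if $\alpha$ was the color of $vz$. All colors at $u$ lie in $R$, and $\beta\notin R$, so $uv$ can be colored with $\beta$. Hence no color of $R$ can be traded, and (c) follows from Claim \ref{kite}.

\case{Property (d).} Let $m,m'$ be $2$-neighbors of $v$, with other neighbors $x,x'$. By (c), neither $vx$ nor $vx'$ is an edge. If $x=x'$, color everything except the $4$-cycle $vmxm'$, and then color this cycle from lists of size $2$. If $x\ne x'$, color the minor $G-\{m,m'\}+\{vx,vx'\}$. Use $\psi(vx)$ on $mx$ and $vm'$, and use $\psi(vx')$ on $m'x'$ and $vm$. So $v$ has at most one $2$-neighbor.

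Now let $vmx$ and $vwz$ be triangles with $d(m)=2$ and $d(w)=3$. By (c), $z=x$. In the proof of (c) for the kite $(m,\{x\})$, the set $R$ consists of the old colors of $mx$ and $vx$. So $\psi(wx)\notin R$, and a color of $R$ is missing at $w$. Recoloring $vw$ trades that color, a contradiction.

\case{Property (e).} Let $Z=\{x,y\}$ and color $G-uv$. A color $\alpha$ missing at $v$ appears at $u$, say on $ux$. Put $\gamma=\psi(vx)$, $\varepsilon=\psi(vy)$, $\eta=\psi(uy)$ and $B=\{\alpha,\gamma,\varepsilon,\eta\}$. Uncolor the edge set $\Gamma$ of $(u,Z)$. Call a color of $B$ \emph{spare} if it is missing at $v$ and can stay missing there when the cycle $vxuy$ is colored with $\alpha,\gamma$ at $x$ and $\varepsilon,\eta$ at $y$. A spare color cannot be traded for a color outside $B$, since that color could then be used on $uv$.

The color $\alpha$ is spare. If $\gamma\ne\eta$, a swap at $x$ shows that $\gamma$ is spare. If $\gamma=\eta$, swaps at $x$ and $y$ show that $\varepsilon$ is spare. By Claim \ref{kite}, the kite $(w,Z')$ trades one of these two spare colors. The color obtained lies in $B\setminus\{\alpha,\gamma,\varepsilon\}$, so it is $\eta$, and $|B|=4$. Thus $\alpha$ and $\gamma$ are spare before the trade, and $\varepsilon$ and $\eta$ are spare after it.

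Let $w'$ be a third small neighbor of $v$. The trade does not affect its edges, and $\psi(vw')\notin B$. So some color of $B$ is missing at $w'$. Choose the coloring in which that color is spare, and put it on $vw'$. This trades it for a color outside $B$, a contradiction.

\case{Property (f).} Let $m$ be the $2$-vertex. Let $u,u'$ be $3$-vertices with neighbors $v,x,y$ and $v,x,y'$, where $vy,vy'\in E(G)$. In every coloring of $G-vm$, the only color missing at $v$ is $\alpha=\psi(mx)$. Hence $\psi(uy)=\alpha$, or else we could recolor $vu$ with $\alpha$. Likewise $\psi(u'y')=\alpha$. Also $\psi(vy)=\psi(ux)$, or else we could swap the colors of $vy$ and $uy$. Call this common color $\varepsilon$.

Swap the colors of $vy$ and $uy$, and those of $ux$ and $mx$. Now $\varepsilon$ is missing at $v$ and at $u'$. Recolor $vu'$ with $\varepsilon$, and use its old color on $vm$. This contradiction proves (f).

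\medskip Let $u,u'$ be twins with neighbors $v,x,y$. The next claim is a variant of the analysis of twins in \cite{YW}.

\begin{claim}\label{twin}
Suppose that all edges are colored except the six edges at $u$ and $u'$. For $a\in\{v,x,y\}$, let $C_a$ be a set of two colors missing at $a$.
\begin{description}
\item[(i)] If $C_v\cap C_x\cap C_y=\emptyset$, then the six edges can be colored from these sets.
\item[(ii)] The set $\{v,x,y\}$ spans an edge of $G$.
\item[(iii)] Let $\{a,b,c\}=\{v,x,y\}$, where $ab$ is an edge, and let $ab$ be uncolored too. Let $L_a,L_b$ be intersecting sets of three colors missing at $a,b$. Unless $C_c\subseteq L_a\cap L_b$, the seven edges can be colored from $L_a$, $L_b$ and $C_c$.
\end{description}
\end{claim}

\begin{proof}
(i) Regard $C_v,C_x,C_y$ as the edges of a multigraph on the colors. It has maximum degree at most $2$, so it has an orientation with all indegrees and outdegrees at most $1$. Color $au$ with the tail of $C_a$, and $au'$ with its head.

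(ii) Otherwise color the minor $G-\{u,u'\}+\{vx,vy,xy\}$. Let $C_a$ consist of the colors of the two new edges at $a$, and apply (i).

(iii) Give $ab$ a color in $L_a\cap L_b$, choosing the one in $C_c$ if there is one. Then apply (i).
\end{proof}

\case{Property (g).} Color $G-\{u,u'\}$ and fix sets $C_v,C_x,C_y$ as in Claim \ref{twin}. Let $\Gamma_0$ be the set of the six edges at $u$ and $u'$.

Suppose that $vx\in E(G)$. Put $L_v=C_v\cup\{\psi(vx)\}$ and $L_x=C_x\cup\{\psi(vx)\}$, and uncolor $vx$. By Claim \ref{twin}(iii), $R=C_y$ is contained in $L_v\cap L_x$. After a trade of one color of $R$ at $v$, the other color would still lie in $L_v\cap L_x$, and Claim \ref{twin}(iii) would complete the coloring. Thus, for $\Gamma=\Gamma_0+vx$,
\[
\text{the two colors of $R$ are missing at $v,x,y$, and neither can be traded at $v$.}\tag{IV}
\]
Let $w$ be loose. If $d(w)=2$, or if $w$ is adjacent to $x$ or $y$, then a color of $R$ is missing at $w$ and can be put on $vw$. Otherwise Claim \ref{kite} applies to a kite $(w,\{z\})$ of defect $1$. Both alternatives contradict (IV). This proves (g1).

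Suppose that $vx,vy\in E(G)$. Put $L_v=C_v\cup\{\psi(vx),\psi(vy)\}$, $L_x=C_x\cup\{\psi(vx)\}$ and $L_y=C_y\cup\{\psi(vy)\}$. Uncolor $\Gamma=\Gamma_0+vx+vy$. As above, $C_y\subseteq L_v\cap L_x\cap L_y$. If this intersection has exactly two colors, we use them on $vx$ and $vy$ and finish by Claim \ref{twin}(i). So it has three colors. Trading any one of them at $v$ would leave exactly two, so none can be traded. Now (g2) follows from Claim \ref{kite}.

For (g3), let $w$ be loose. By (g1) and Claim \ref{twin}(ii), the only edge spanned by $\{v,x,y\}$ is $xy$. Put $L_x=C_x\cup\{\psi(xy)\}$, $L_y=C_y\cup\{\psi(xy)\}$ and $B=L_x\cap L_y$. Uncolor $\Gamma=\Gamma_0+xy$. By Claim \ref{twin}(iii), $C_v\subseteq B$, and this stays true when a color of $C_v$ is traded and $C_v$ is updated accordingly. A kite of defect $1$ with vertex $w$ makes such a trade. So $|B|=3$, and each color of $B$ lies in $C_v$ before or after the trade. If $w'$ is a further $3^-$-neighbor of $v$, then $\psi(vw')\notin B$, and some color of $B$ is missing at $w'$. In one of the two colorings, putting that color on $vw'$ destroys the inclusion $C_v\subseteq B$, a contradiction.

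\case{Property (h).} If three $3$-vertices have the same neighbors, color $G$ without their edges. These edges form a $K_{3,3}$, and each has at least three available colors. They can be colored by Galvin's theorem \cite{Ga} that a bipartite graph of maximum degree $\Delta$ is edge-colorable from any lists of size $\Delta$. So suppose that $u,u'$ and $w,w'$ are disjoint pairs of twins, with neighbors $v,x,y$ and $v,x',y'$.

First suppose that one of the two triples spans an edge at $v$, say $vx$. Take $R=\{\alpha,\alpha'\}$ as in (IV). Neither color of $R$ is missing at $w$ or $w'$, since we could put it on $vw$ or $vw'$. So we may assume that $\psi(wx')=\psi(w'y')=\alpha$ and $\psi(wy')=\psi(w'x')=\alpha'$. In particular, $x',y'\notin\{x,y\}$. By Claim \ref{twin}(ii) and symmetry, $vx'$ or $x'y'$ is an edge. If $vx'$ is an edge, swap the colors of $vx'$ and $wx'$. If $x'y'$ is an edge, of color $\varepsilon$, recolor it with $\alpha$, and recolor $wx'$ and $w'y'$ with $\varepsilon$. Then recolor one of $vw,vw'$ with $\alpha$, choosing the one of color $\varepsilon$ if there is one. In both cases $\alpha$ is traded, contrary to (IV).

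So neither triple spans an edge at $v$, and hence $xy$ and $x'y'$ are edges. The vertices $x,y,x',y'$ are distinct, for otherwise the previous paragraph applies to a common vertex in place of $v$. Color the minor $G-\{u,u',w,w'\}+\{vx,vy,vx',vy'\}$, and let $Q$ be the set of colors of the four new edges. Delete these edges and uncolor $xy$ and $x'y'$. For $a\in\{x,y,x',y'\}$, choose a set $L_a$ of three missing colors that contains the colors of the two edges just removed at $a$. Put $B=L_x\cap L_y$ and $B'=L_{x'}\cap L_{y'}$.

The sets $Q\setminus B$ and $Q\setminus B'$ are nonempty. If they were the same singleton, then $B=B'$ would equal all four sets $L_a$ and so contain $Q$, which is absurd. Hence $Q$ splits into two pairs $C\not\subseteq B$ and $C'\not\subseteq B'$. Apply Claim \ref{twin}(iii) to $u,u'$ with the pair $C$ at $v$, and to $w,w'$ with the pair $C'$ at $v$. This colors $G$, a contradiction.

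\medskip Thus $G$ has properties (a)--(h), contrary to Lemma \ref{unavoid}. Taking $k=\Delta+1$ gives Theorem \ref{main}(2). \qed

\section{Conclusion}

Theorem \ref{main}(1) settles the TCC for $K_5$-minor-free graphs. For $\Delta=6$, the excluded minor was used only to obtain a vertex $4$-coloring and the matching of Lemma \ref{first}. The same proof therefore gives a total $8$-coloring of every $4$-colorable graph with $\Delta\le6$ in which each odd set $X$ of $6$-vertices satisfies $\partial(X)\ge6$.

Theorem \ref{main}(2) brings the threshold for $\chi''=\Delta+1$ down to the one known for planar graphs. Its proof does not use the planar theorem of \cite{KSS}, and so it also reproves that theorem. Yang and Wu \cite{YW} conjectured that the equality holds for all $K_5$-minor-free graphs with $\Delta\ge4$. We have not settled the cases $4\le\Delta\le8$, which to our knowledge are open even for planar graphs.

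\end{document}
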